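\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\ric}{{\rm Ric}}
\newcommand{\kato}{{\rm k}}
\newcommand{\gopt}{{\rm OptGeo}}

\begin{document}

\title[Non-branching under Kato and integral Ricci bounds]
{The sharp threshold for non-branching and optimal maps\\ under Kato and integral Ricci bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Kato bounds and which $L^p$-bounds on the negative part of the Ricci curvature prevent geodesics from branching in Gromov-Hausdorff limits. If the Kato constants at time $t$ are bounded by $tK(t)$, with $K$ non-increasing, then all limits are non-branching exactly when $\int_0^1 t^{-1}K(t)^{-1/2}\,\d t=\infty$. If the normalized $L^p$-norms are bounded by a non-decreasing sequence $K_p$, the condition is $\sum_p K_p^{-1/2}=\infty$. The same conditions characterize the validity of the Brenier-McCann theorem in the limits.

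Collapsing is allowed and no smallness is assumed. In particular, a bound on the mean of $\exp\sqrt{\ric_-}$ excludes branching, whereas no bound in a single $L^p$ with $p<\infty$ does, however small.
\end{abstract}

\maketitle

\section{Introduction}

A large part of the theory of lower Ricci curvature bounds survives when the negative part $\ric_-$ of the Ricci curvature is controlled only on average. Petersen and Wei \cite{PW} proved volume comparison and precompactness for $n$-manifolds on which $\ric_-$ is small in $L^p$ for some $p>n/2$. Carron, Mondello and Tewodrose \cite{CMT1,CMT2} developed a structure theory under the weaker Kato bounds. They showed, among other things, that the limit spaces are rectifiable and have constant dimension.

Geodesics are more sensitive. Whether they can branch in a limit of manifolds with a uniform lower Ricci bound was a long-standing problem, see \cite[Section 1.3]{CN}. Rajala and Sturm \cite{RS} proved that such limits are essentially non-branching. Deng \cite{De}, building on the work of Colding and Naber \cite{CN}, proved that all $RCD(K,N)$-spaces are non-branching. On the other hand, Carron, Mondello and Tewodrose \cite{CMT3} found a non-collapsed strong Kato limit which is not even essentially non-branching. This leaves the problem of locating the transition. To our knowledge it was not known whether branching is possible under the hypotheses of Petersen and Wei, nor whether it is excluded by any Kato or integral bound which allows $\ric_-$ to be unbounded. We solve the problem for both kinds of bounds.

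We need the following notation. Manifolds are connected, have no boundary and have dimension $n\ge2$. The function $\ric_-\ge0$ is the smallest one with $\ric\ge-\ric_-\,g$. If $P_s$ is the heat semigroup of a complete manifold $M$, its Kato constants are
\[
 \kato_t(M)=\sup_{x\in M}\int_0^t P_s\ric_-(x)\,\d s .
\]
By a \emph{limit} of manifolds we mean a pointed measured Gromov-Hausdorff limit, where the volume measures may be multiplied by constants. We say that $(X,\sfd,\mm)$ \emph{has unique optimal maps} if for all $\mu_0,\mu_1\in\mathscr P_2(X)$ with $\mu_0\ll\mm$ there is exactly one optimal geodesic plan from $\mu_0$ to $\mu_1$, and this plan is induced by a map. The remaining terminology is recalled in Section \ref{sec:preli}.

\begin{theorem}\label{thm:kato}
Let $n\ge2$ and let $K\colon(0,1]\to(0,\infty)$ be non-increasing. Consider complete $n$-manifolds $M$ with
\begin{equation}\label{eq:kato}
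 \kato_t(M)\le tK(t)\qquad\text{for all }t\in(0,1].
\end{equation}
\begin{enumerate}
\item[(i)] If
\begin{equation}\label{eq:osgood}
 \int_0^1\frac{\d t}{t\sqrt{K(t)}}=\infty,
\end{equation}
then every limit of such manifolds is non-branching and has unique optimal maps.
\item[(ii)] If \eqref{eq:osgood} fails, then there are smooth metrics on the $n$-torus which satisfy \eqref{eq:kato} and converge in $C^1$ to a Riemannian metric which is not essentially non-branching and does not have unique optimal maps.
\end{enumerate}
\end{theorem}

A uniform lower Ricci bound gives \eqref{eq:kato} with constant $K$. The function $K(t)=\log^\alpha(e/t)$, $\alpha\ge0$, satisfies \eqref{eq:osgood} exactly when $\alpha\le2$.

For integral bounds the threshold takes the form of Carleman's condition from the moment problem. On a closed manifold we write $\|\cdot\|_p$ for the $L^p$-norm with respect to the volume normalized to have total mass one.

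\begin{theorem}\label{thm:moments}
Let $n\ge2$ and let $0<K_1\le K_2\le\cdots$. Consider closed $n$-manifolds with
\begin{equation}\label{eq:moments}
 \|\ric_-\|_p\le K_p\qquad\text{for all }p\in\N .
\end{equation}
\begin{enumerate}
\item[(i)] If $\sum_pK_p^{-1/2}=\infty$, then every sequence of such manifolds with bounded diameters and normalized volumes has a subsequence converging in the measured Gromov-Hausdorff sense. Every limit obtained in this way is non-branching and has unique optimal maps.
\item[(ii)] If $\sum_pK_p^{-1/2}<\infty$, then the conclusion of Theorem \ref{thm:kato}(ii) holds with \eqref{eq:moments} in place of \eqref{eq:kato}.
\end{enumerate}
\end{theorem}

A bound on the mean of $\exp(\lambda\sqrt{\ric_-})$ gives \eqref{eq:moments} with $K_p=Cp^2$. Conversely, for $0<\alpha<1/2$ and small $\eta>0$, the bounds \eqref{eq:moments} with $K_p=\eta p^{1/\alpha}$ control the mean of $\exp(\ric_-^\alpha)$. Both facts follow by expanding the exponential. Thus we have the following consequence.

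\begin{corollary}
Limits of closed $n$-manifolds with uniformly bounded diameters and uniformly bounded means of $\exp(\lambda\sqrt{\ric_-})$, for some $\lambda>0$, are non-branching and have unique optimal maps. The square root cannot be replaced by a smaller power. Moreover, for every $p<\infty$ and $\delta>0$ there is a non-collapsed limit of $n$-tori with $\|\ric_-\|_p\le\delta$ and diameters at most $C(n)$ which is not essentially non-branching.
\end{corollary}

Neither non-branching nor the uniqueness of optimal maps is preserved under limits in general. We deduce the positive results from the fact that both are preserved when a space is approximated by $RCD$-spaces whose curvature bounds deteriorate slowly enough.

\begin{theorem}\label{thm:criterion}
Let $(X,\sfd,\mm)$ be a proper geodesic metric measure space, let $2\le N<\infty$, and let $K\colon(0,1]\to[1,\infty)$ be a non-increasing function satisfying \eqref{eq:osgood}. Suppose that for every $\eps\in(0,1]$ there are a distance $\sfd_\eps$ and a measure $\mm_\eps$ on $X$ such that
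\begin{equation}\label{eq:approx}
 \sfd\le\sfd_\eps\le(1+\eps)\sfd,\qquad \mm\le\mm_\eps\le2\mm,
\end{equation}
and $(X,\sfd_\eps,\mm_\eps)$ is an $RCD(-K(\eps),N)$-space. Then $(X,\sfd,\mm)$ is non-branching and has unique optimal maps.
\end{theorem}

Geodesics of $\sfd$ are only almost geodesics of $\sfd_\eps$, so Deng's theorem cannot be applied to them. We prove instead a linear estimate for the separation of two almost geodesics, Proposition \ref{prop:seven}. It does not rely on the continuity of tangent cones along geodesics, and it contains the non-branching theorem of \cite{De} as a special case.

The statements on optimal maps extend the theorems of Brenier \cite{Br} for Euclidean spaces, of McCann \cite{Mc} for manifolds, and of Gigli, Rajala and Sturm \cite{GRS} for $RCD(K,N)$-spaces. The more general theorem of Cavalletti and Mondino \cite{CM} assumes the measure contraction property, which is not among our hypotheses.

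\section{Preliminaries}\label{sec:preli}

All metric measure spaces are proper and geodesic, and their measures are locally finite and have full support. For background on optimal transportation we refer to \cite{Vi}.

\subsection{Geodesics and optimal plans}
Geodesics are minimizing and have constant speed. A set of geodesics $[0,1]\to X$ is \emph{non-branching} if any two of its members which agree on $[0,t]$ for some $t>0$ are equal. The space is non-branching if the set of all its geodesics is.

We denote by $\gopt(\mu_0,\mu_1)$ the set of optimal geodesic plans. These are the probability measures on geodesics $[0,1]\to X$ under which the law of $(\gamma_0,\gamma_1)$ is an optimal coupling of $\mu_0$ and $\mu_1$ for the cost $\sfd^2$. A plan is \emph{induced by a map} if $\gamma$ is almost surely a function of $\gamma_0$. The space is \emph{essentially non-branching} if every optimal geodesic plan between absolutely continuous measures is concentrated on a non-branching set.

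The support of an optimal coupling is cyclically monotone. If $Z$ is compact and $\Gamma\subset Z\times Z$ is cyclically monotone, there is $\psi\in C(Z)$ such that $y$ minimizes $\sfd^2(x,\cdot)-\psi$ on $Z$ whenever $(x,y)\in\Gamma$, see \cite[Chapter 5]{Vi}.

Finally, $RCD(-K,N)$-spaces with $K\ge0$ have unique optimal maps \cite{GRS}. If the union of the supports of $\mu_0=\rho_0\mm$ and $\mu_1$ has diameter at most $D$, the intermediate measures have densities $\rho_t$ with
\begin{equation}\label{eq:density}
 \|\rho_t\|_\infty\le(1-t)^{-N}e^{tD\sqrt{NK}}\|\rho_0\|_\infty,\qquad 0\le t<1,
\end{equation}
see \cite[Theorem 1.1]{CM}.

\subsection{The heat flow}
Let $(Y,\sfd,\mm)$ be an $RCD(-1,N)$-space, let $s\in(0,1]$, and let $C$ denote constants depending only on $N$. The heat kernel $p_s$ is symmetric and locally Lipschitz, and $p_s(x,\cdot)$ is a probability density. By \cite{JLZ}, with $v=\mm(B(x,\sqrt s))$,
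\begin{equation}\label{eq:gauss}
 \frac{e^{-\sfd^2(x,\cdot)/3s}}{Cv}\le p_s(x,\cdot),\qquad
 p_s(x,\cdot)+\sqrt s\,|\nabla p_s(x,\cdot)|\le\frac{Ce^{-\sfd^2(x,\cdot)/5s}}{v}.
\end{equation}
Since $2/5>1/3$, these bounds and the Bishop-Gromov inequality give
\begin{equation}\label{eq:fisher}
 \int\frac{|\nabla p_s(x,\cdot)|^2}{p_s(x,\cdot)}\,\d\mm\le\frac Cs .
\end{equation}
From \cite{AGS,AGMR} we use the $L^\infty$-to-Lipschitz regularization in the form
\begin{equation}\label{eq:tv}
 \|p_s(x,\cdot)-p_s(x',\cdot)\|_{L^1}\le C\,\sfd(x,x')/\sqrt s .
\end{equation}
From the same papers we use the Bakry-\'Emery estimate: for compactly supported Lipschitz $g$, the slope of $P_sg$ satisfies at every point
\begin{equation}\label{eq:be}
 ({\rm lip}\,P_sg)^2\le e^{2s}P_s|\nabla g|^2 .
\end{equation}

For $o\in Y$ write $\sfd_o=\sfd(o,\cdot)$. The Laplacian comparison theorem \cite{Gi} gives $\Delta\sfd_o^2\le2N+2\sqrt N\sfd_o$ in the sense of distributions. Testing it against the heat kernel shows that $M(s)=P_s\sfd_o^2(x)$ satisfies $M'\le2N+2\sqrt{NM}$. The square of the right-hand side below is a supersolution of this inequality, and therefore
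\begin{equation}\label{eq:moment}
 P_s\sfd_o(x)\le\sqrt{M(s)}\le\sqrt{\sfd_o^2(x)+2Ns}+\sqrt N s .
\end{equation}

\subsection{Kato bounds}
We use the following form of the main theorem of \cite{CMT2}. If $M$ is a complete $n$-manifold with $\kato_T(M)\le\kappa\le1/(3n)$, then there is $\varphi\in C^2(M)$ with $0\le\varphi\le4\kappa$ such that $(M,e^{2\varphi}g,e^{2\varphi}{\rm vol}_g)$ is an $RCD(-4\kappa/T,3n)$-space. As explained there, this passes to limits by the compactness and stability of the $RCD$ condition. That is, every limit $(X,\sfd,\mm)$ of such manifolds carries a distance $\bar\sfd$ and a measure $\bar\mm$ such that
\begin{equation}\label{eq:timechange}
 \sfd\le\bar\sfd\le e^{4\kappa}\sfd,\qquad \mm\le\bar\mm\le e^{8\kappa}\mm,\qquad
 (X,\bar\sfd,\bar\mm)\text{ is }RCD(-4\kappa/T,3n).
\end{equation}

Now let $M$ be closed, let $\mm$ be its normalized volume and let $p_s$ be the heat kernel with respect to $\mm$. If $\kato_T(M)\le1/(3n)$, the same theorem gives doubling and Poincar\'e inequalities up to the scale $\sqrt T$, with constants depending only on $n$. Hence, by \cite[Chapter 5]{SC},
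\begin{equation}\label{eq:diagonal}
 p_s\le\frac{C(n)}{\inf_x\mm(B(x,\sqrt s))}\qquad\text{for }s\le T .
\end{equation}
In the other direction, suppose that $p_s\le C_0s^{-\alpha}$ for all $s\le t$, where $C_0,\alpha\ge1$. Since $P_s\ric_-\le(P_s\ric_-^p)^{1/p}\le(C_0s^{-\alpha})^{1/p}\|\ric_-\|_p$, we then have
\begin{equation}\label{eq:lptokato}
 \kato_t(M)\le2C_0\,t^{1-\alpha/p}\|\ric_-\|_p\qquad\text{for all }p\ge2\alpha .
\end{equation}

\section{Proof of Theorem \ref{thm:criterion}}

The plan is to bound from below the time that two geodesics with a common origin need in order to multiply their distance by a fixed factor. When the distance is $r$, we may work in the space with $\eps=r^2$, and the time will be at least of order $K(r^2)^{-1/2}$. Branching geodesics would have to pass through all small scales in finite time, which \eqref{eq:osgood} forbids.

To obtain the estimate at one scale we replace the points of the two curves by heat kernels, as in \cite{GM}. We then compare the two resulting curves of measures with their average. Rajala and Sturm \cite{RS} detect branching by such a comparison of entropies, and Deng \cite{De} by a related comparison of volumes of small balls. We use a quadratic substitute for the entropy, which requires only bounded test functions. The control of the excess through the heat flow goes back to \cite{CN}.

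\begin{proposition}\label{prop:seven}
For every $N\in[2,\infty)$ there are $c_0\in(0,1)$ and $A\ge1$ with the following property. Let $\tau,r>0$, $a,b\ge\tau$ and $0\le h\le c_0\tau$. Let $o,x_i,y_i,z_i$, $i=1,2$, be points of an $RCD(-\tau^{-2},N)$-space such that
\[
 \sfd(o,x_i)\le a,\quad \sfd(x_i,y_i)\le h,\quad \sfd(y_i,z_i)\le b,\quad
 \sfd(o,z_i)\ge a+h+b-\frac{r^2}{\tau}.
\]
If $\sfd(x_1,x_2)\le r$, then $\sfd(y_1,y_2)\le Ar$.
\end{proposition}

\begin{proof}
In the first step we introduce the two curves of heat kernels. In the second we show that both move with velocity close to $\nabla\sfd_o$. In the third we differentiate a quantity which measures their separation, and observe that the common velocity cancels. In the fourth we return from heat kernels to points.

The statement is scale invariant, so we take $\tau=1$. We may assume $h>0$. Constants $C$ depend only on $N$. Put $s=(A_0r)^2$, where $A_0=A_0(N)\ge1$ is chosen in Step 4. If $s>1$, then $\sfd(y_1,y_2)\le r+2\le3A_0r$. So we may assume $r^2\le s\le1$.

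\medskip
\textbf{Step 1: Two curves of heat kernels.}\\
Let $\gamma^i$ be a geodesic from $x_i$ to $y_i$ parametrized on $[0,h]$. Its speed is at most one. Set $\rho^i_t=p_s(\gamma^i_t,\cdot)$. By symmetry and \eqref{eq:gauss}, the function $t\mapsto\rho^i_t(y)$ is Lipschitz, with a constant that has Gaussian decay in $y$. Thus for almost every $t$ the derivatives $\partial_t\rho^i_t$ exist $\mm$-almost everywhere. For such $t$, dominated convergence gives
\[
 \mathcal L^i_t(g):=\int g\,\partial_t\rho^i_t\,\d\mm=\frac{\d}{\d t}P_sg(\gamma^i_t)
\]
for all Borel functions $g$ of at most linear growth.

Write $\langle g,g'\rangle_{i,t}=\int\langle\nabla g,\nabla g'\rangle\rho^i_t\,\d\mm$, and let $\mathcal G^i_t$ be the space of locally Lipschitz functions of at most linear growth with $\|g\|_{i,t}<\infty$. Then
\begin{equation}\label{eq:speed}
 |\mathcal L^i_t(g)|\le e^s\|g\|_{i,t}\qquad\text{for all }g\in\mathcal G^i_t .
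\end{equation}
For compactly supported $g$ this follows from \eqref{eq:be}. The general case follows by multiplying $g$ by $1$-Lipschitz cut-off functions, because $\rho^i_t$ and $\partial_t\rho^i_t$ have Gaussian decay.

\medskip
\textbf{Step 2: The two velocities almost agree.}\\
By \eqref{eq:speed}, the functional $\mathcal L^i_t$ is represented by a vector $V$ of norm at most $e^s$ in the Hilbert space obtained by completing $\mathcal G^i_t$. As $\|\sfd_o\|_{i,t}\le1$, we have
\[
 \|V-\sfd_o\|_{i,t}^2\le e^{2s}+1-2\mathcal L^i_t(\sfd_o)=:E_i(t).
\]
Consequently
\begin{equation}\label{eq:velocity}
 \big|\mathcal L^i_t(g)-\langle g,\sfd_o\rangle_{i,t}\big|\le\sqrt{E_i(t)}\,\|g\|_{i,t}\qquad\text{for all }g\in\mathcal G^i_t .
\end{equation}
Since $a,b\ge1$, inequality \eqref{eq:moment} gives $P_s\sfd_o(x_i)\le a+2Ns$ and $P_s\sfd_{z_i}(y_i)\le b+2Ns$. From $\sfd_o\ge\sfd(o,z_i)-\sfd_{z_i}$ we obtain $P_s\sfd_o(y_i)\ge a+h-r^2-2Ns$. Therefore
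\begin{equation}\label{eq:excess}
\begin{split}
 \int_0^hE_i(t)\,\d t&=(e^{2s}+1)h-2\big(P_s\sfd_o(y_i)-P_s\sfd_o(x_i)\big)\\
 &\le(e^{2s}-1)h+2r^2+8Ns\le Cs .
\end{split}
\end{equation}

\medskip
\textbf{Step 3: Differentiating the separation.}\\
We drop the index $t$ from the densities and define
\[
 f=\frac{\rho^1-\rho^2}{\rho^1+\rho^2},\qquad
 \Theta(t)=\int f^2\,\frac{\rho^1+\rho^2}2\,\d\mm .
\]
The function $f$ is locally Lipschitz and $|f|\le1$. The partial derivatives of the integrand with respect to $\rho^1$ and $\rho^2$ are $g_1$ and $-g_2$, where
\[
 g_1=f-\tfrac12f^2,\qquad g_2=f+\tfrac12f^2 .
\]
They are bounded. Hence $\Theta$ is Lipschitz and $\Theta'(t)=\mathcal L^1_t(g_1)-\mathcal L^2_t(g_2)$ for almost every $t$.

We have $|\nabla g_i|\le2|\nabla f|\le4(|\nabla\rho^1|+|\nabla\rho^2|)/(\rho^1+\rho^2)$, and so
\[
 |\nabla g_i|^2\rho^i\le16\left(\frac{|\nabla\rho^1|^2}{\rho^1}+\frac{|\nabla\rho^2|^2}{\rho^2}\right).
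\]
By \eqref{eq:fisher}, $\|g_i\|_{i,t}\le C/\sqrt s$. The essential point is the identity
\[
 \rho^1\nabla g_1=\frac{2\rho^1\rho^2}{\rho^1+\rho^2}\,\nabla f=\rho^2\nabla g_2 ,
\]
which shows that $\langle g_1,\sfd_o\rangle_{1,t}=\langle g_2,\sfd_o\rangle_{2,t}$. Thus \eqref{eq:velocity} yields $|\Theta'|\le Cs^{-1/2}(\sqrt{E_1}+\sqrt{E_2})$. By \eqref{eq:excess} and the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:theta}
 \Theta(h)\le\Theta(0)+C\sqrt h .
\end{equation}

\medskip
\textbf{Step 4: Returning to distances.}\\
Let $\delta(t)=\frac12\|\rho^1_t-\rho^2_t\|_{L^1}$. With respect to the probability measure $\frac12(\rho^1+\rho^2)\mm$, the numbers $\delta$ and $\Theta$ are the means of $|f|$ and $f^2$. Hence $\delta^2\le\Theta\le\delta$. By \eqref{eq:tv} and \eqref{eq:theta},
\[
 \delta(h)^2\le C/A_0+C\sqrt{c_0}\le1/4
\]
once $A_0$ is large and $c_0$ is small, depending only on $N$.

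Suppose $R=\sfd(y_1,y_2)>0$. By \eqref{eq:moment} we have $\int\sfd_{y_i}\rho^i_h\,\d\mm\le3\sqrt{Ns}$. Markov's inequality now gives
\[
 \frac12\ge\delta(h)\ge\int_{B(y_1,R/2)}(\rho^1_h-\rho^2_h)\,\d\mm\ge1-\frac{12\sqrt{Ns}}R .
\]
This proves the proposition with $A=24\sqrt NA_0$.
\end{proof}

For the rest of this section $X$ is as in Theorem \ref{thm:criterion}. For $j\in\N$ put
\[
 r_j=(3A)^{-j},\qquad \sigma_j=K(r_j^2)^{-1/2},\qquad G=\{j\in\N:\sigma_j\ge j^{-2}\}.
\]
The sequence $\sigma_j\le1$ is non-increasing, and $\sum_j\sigma_j=\infty$ by \eqref{eq:osgood}. The indices outside $G$ contribute a finite amount, so
\begin{equation}\label{eq:sumG}
 \sum_{j\in G}\sigma_j=\infty .
\end{equation}
The next lemma is a unique continuation property for geodesics. For non-branching we would only need the case where the geodesics agree near $0$. The full statement will give the optimal maps.

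\begin{lemma}\label{lma:contact}
Let $\gamma^1,\gamma^2\colon[0,L]\to X$, $0<L\le1$, be unit speed geodesics with $\gamma^1_0=\gamma^2_0$. Suppose that there is $C_1<\infty$ such that for all large $j\in G$
\begin{equation}\label{eq:contact}
 \sfd(\gamma^1_t,\gamma^2_t)\le C_1r_j\qquad\text{for }0\le t\le j^{-5}.
\end{equation}
Then $\gamma^1=\gamma^2$ on $[0,L/2]$.
\end{lemma}

\begin{proof}
Suppose not. Then there is $j_0$ such that for each $j\ge j_0$ there is a first time $t_j\in(0,L/2]$ with $\sfd(\gamma^1_{t_j},\gamma^2_{t_j})=r_j$. These times decrease. We claim that
\begin{equation}\label{eq:gap}
 t_{j-1}-t_j>\frac{c_0}2\min\{t_j,\sigma_j\}\qquad\text{for }j>j_0 .
\end{equation}
If this fails, apply Proposition \ref{prop:seven} in $(X,\sfd_\eps,\mm_\eps)$ with $\eps=r_j^2$, $\tau=\min\{t_j,\sigma_j\}$ and $r=2r_j$. For $o,x_i,y_i,z_i$ take the points of $\gamma^i$ at the times $0,t_j,t_{j-1},L$, and let
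\[
 (a,h,b)=(1+\eps)(t_j,\;t_{j-1}-t_j,\;L-t_{j-1}).
\]
The hypotheses hold because $K(\eps)\le\tau^{-2}$, $b\ge L/2\ge\tau$ and $\sfd_\eps(o,z_i)\ge L\ge a+h+b-\eps$. We obtain $r_{j-1}\le2Ar_j$, which is false. This proves \eqref{eq:gap}.

Let $S=\{j>j_0:\sigma_j\le t_j\}$ and $F=\{j>j_0:\sigma_j>t_j\}$. By \eqref{eq:gap},
\[
 \sum_{j\in S}\sigma_j<\infty,\qquad\text{and}\qquad t_j\le\frac{t_{j-1}}{1+c_0/2}\quad\text{for }j\in F .
\]
Choose $m\in\N$ with $(3A)^m>C_1$. For large $j\in G$, assumption \eqref{eq:contact} gives $t_{j-m}>j^{-5}$. Hence $F$ has at most $m+C\log j$ elements in $[1,j]$, which is fewer than $S$ has.

It follows that if a large $j\in G$ is the $l$-th element of $F$, then the $l$-th element $j'$ of $S$ is smaller than $j$, and so $\sigma_j\le\sigma_{j'}$. The map $j\mapsto j'$ is injective. Thus $\sum_{j\in F\cap G}\sigma_j<\infty$ as well, contradicting \eqref{eq:sumG}.
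\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Non-branching follows directly from Lemma \ref{lma:contact}. For the optimal maps the difficulty is that Proposition \ref{prop:seven} needs a point $o$ lying behind the starting point of the transport. In Step 2 we find such points in the approximating spaces. In Step 3 we use them to verify \eqref{eq:contact}, and in Step 4 we conclude.

\medskip
\textbf{Step 1: Non-branching.}\\
Suppose that two distinct geodesics agree on an initial interval. They have the same speed, and we parametrize them by arc length. Let $[0,t_*]$ be the largest initial interval on which they agree. For small $\delta>0$, Lemma \ref{lma:contact} applies to their restrictions to $[t_*-\delta,t_*+3\delta]$. It shows that they agree up to $t_*+\delta$, a contradiction.

\medskip
\textbf{Step 2: Extending the transport backwards.}\\
Let $Z\subset X$ be compact and non-empty, and let $\psi\in C(Z)$. Call $y\in Z$ a \emph{target} of $x$ if it minimizes $\sfd^2(x,\cdot)-\psi$ on $Z$. Our aim in this step and the next is to show that for $\mm$-almost every $x$ there is only one geodesic from $x$ to the set of its targets. It is enough to consider $x$ in a ball $B(x_0,R)\supset Z$. Constants $C$ may now depend on this ball, but not on $j$.

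For $j\in G$, $j\ge2$, put $\eps=r_j^2$ and $\lambda=j^{-4}$, so that $\lambda\le\lambda\sqrt{K(\eps)}\le j^{-2}$. Let $B$ and $B'$ be the closed $\sfd_\eps$-balls about $x_0$ of radii $2R$ and $2R(1+2\lambda)$. Note that $B\supset B(x_0,R)$. Consider the pairs $(o,z)\in B\times Z$ for which $z$ minimizes $(1-\lambda)\sfd_\eps^2(o,\cdot)-\psi$ on $Z$. Let $U_j\subset B'$ be the compact set of all $x$ such that
\[
 \sfd_\eps(o,x)=\lambda\sfd_\eps(o,z),\qquad \sfd_\eps(x,z)=(1-\lambda)\sfd_\eps(o,z)
\]
for one of these pairs.

The pairs form a cyclically monotone set for $\sfd_\eps^2$. A Borel selection $o\mapsto z$ is therefore an optimal map from the normalized restriction of $\mm_\eps$ to $B$. Its intermediate measure at time $\lambda$ is concentrated on $U_j$. By \eqref{eq:density} and the Bishop-Gromov inequality,
\[
 \mm_\eps(U_j)\ge(1-\lambda)^Ne^{-4R\lambda\sqrt{NK(\eps)}}\mm_\eps(B),\qquad
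 \mm_\eps(B')\le(1+2\lambda)^Ne^{4R\lambda\sqrt{NK(\eps)}}\mm_\eps(B).
\]
Together with \eqref{eq:approx} this gives $\mm(B(x_0,R)\setminus U_j)\le\mm_\eps(B'\setminus U_j)\le Cj^{-2}$. By the Borel-Cantelli lemma, almost every $x\in B(x_0,R)$ belongs to $U_j$ for all large $j\in G$.

\medskip
\textbf{Step 3: Geodesics to the targets coincide.}\\
Fix such a point $x$. For large $j\in G$ let $(o,z)$ be a corresponding pair and put $\ell=\sfd_\eps(o,z)$. Let $y$ be any target of $x$, and put $w=\sfd_\eps(x,y)$. The minimizing properties of $y$ and $z$, together with \eqref{eq:approx}, give
\begin{align*}
 w^2-\psi(y)&\le(1-\lambda)^2\ell^2-\psi(z)+C\eps,\\
 (1-\lambda)\ell^2-\psi(z)&\le(1-\lambda)\sfd_\eps^2(o,y)-\psi(y).
\end{align*}
We add these and use the identity $w^2+\lambda(1-\lambda)\ell^2=(1-\lambda)(\lambda\ell+w)^2+\lambda(w-(1-\lambda)\ell)^2$. The result is
\[
 (1-\lambda)\big[(\lambda\ell+w)^2-\sfd_\eps^2(o,y)\big]+\lambda\big(w-(1-\lambda)\ell\big)^2\le C\eps .
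\]
Both terms on the left are non-negative, the first by the triangle inequality. Since $\eps/\lambda\to0$, the second term shows that $\ell\to\sfd(x,y)$ as $j\to\infty$ in $G$. So all targets of $x$ are at the same distance $L$ from $x$. There is nothing more to prove if $L=0$. If $L>0$, then for large $j\in G$ we have $\ell\ge L/2$, and the first term gives
\[
 \sfd_\eps(o,y)\ge\lambda\ell+L-C\eps/L\qquad\text{for every target $y$ of $x$.}
\]

Let $\gamma^1,\gamma^2$ be unit speed geodesics from $x$ to targets of $x$, and let $t\le j^{-5}$. Apply Proposition \ref{prop:seven} in $(X,\sfd_\eps,\mm_\eps)$ with $x_i=x$, $y_i=\gamma^i_t$, $z_i=\gamma^i_L$ and
\[
 a=\lambda\ell,\quad h=(1+\eps)t,\quad b=(1+\eps)(L-t),\quad \tau=\lambda L/2,\quad r=(L+C/L)^{1/2}r_j .
\]
For large $j\in G$ we have $\tau\le\min\{a,b,\sigma_j\}$ and $h\le c_0\tau$, so the proposition does apply, and it gives \eqref{eq:contact}. By Lemma \ref{lma:contact}, used on $[0,\min\{L,1\}]$, the two geodesics agree on an initial interval. By Step 1 they are equal.

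\medskip
\textbf{Step 4: Optimal plans.}\\
Let $\pi\in\gopt(\mu_0,\mu_1)$ with $\mu_0\ll\mm$, and let $\Gamma$ be the support of the law of $(\gamma_0,\gamma_1)$. Exhaust $X$ by an increasing sequence of closed balls $Z$, and apply Steps 2 and 3 to the functions $\psi$ associated with the sets $\Gamma\cap(Z\times Z)$. For $\mu_0$-almost every $x$ there is then at most one geodesic $\gamma$ with $\gamma_0=x$ and $(\gamma_0,\gamma_1)\in\Gamma$. Hence $\pi$ is induced by a map. As this also holds for the average of any two elements of the non-empty convex set $\gopt(\mu_0,\mu_1)$, that set has exactly one element.
\end{proof}

\begin{remark}
Only finitely many points enter Proposition \ref{prop:seven}, and its hypotheses allow an error. For this reason the argument covers all geodesics of a limit space. We never need to know whether they are limits of geodesics of the approximating manifolds.
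\end{remark}

\section{Proof of Theorems \ref{thm:kato}(i) and \ref{thm:moments}(i)}

\begin{proof}[Proof of Theorem \ref{thm:kato}(i)]
Let $(X,\sfd,\mm)$ be a limit and let
\[
 \mathcal E=\{\eps\in(0,1]:\eps K(\eps^2)\le1/(8n)\}.
\]
For $\eps\in\mathcal E$ we use \eqref{eq:timechange} with $T=\eps^2$ and $\kappa=TK(T)\le\eps/(8n)$. This gives an $RCD(-4K(\eps^2),3n)$ structure on $X$ which satisfies \eqref{eq:approx}.

By \eqref{eq:osgood}, the function $\eps^{-1}K(\eps^2)^{-1/2}$ has infinite integral over $(0,1]$. Outside $\mathcal E$ it is at most $\sqrt{8n/\eps}$, so its integral over $\mathcal E$ is infinite. In particular $\mathcal E$ accumulates at $0$. Define
\[
 K^*(\eps)=1+4\inf\{K(\delta^2):\delta\in\mathcal E,\ \delta\le\eps\}.
\]
This function is finite and non-increasing. On $\mathcal E$ it is at most $(4+1/K(1))K(\eps^2)$, so it satisfies \eqref{eq:osgood}. For every $\eps$ there is $\delta\in\mathcal E$ with $\delta\le\eps$ and $4K(\delta^2)\le K^*(\eps)$. Thus Theorem \ref{thm:criterion} applies with $K^*$ and $N=3n$.
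\end{proof}

To pass from \eqref{eq:moments} to a Kato bound we need a lower bound for the volumes of balls. Since nothing is assumed to be small, the volume comparison of \cite{PW} does not apply directly. We use its differential inequality instead, with an exponent that depends on the volume.

\begin{lemma}\label{lma:volume}
Suppose $\sum_pK_p^{-1/2}=\infty$. Let $M$ be a closed $n$-manifold of diameter at most $D$ which satisfies \eqref{eq:moments}, and let $\mm$ be its normalized volume. Then $\mm(B(x,r))\ge cr^{4n}$ for all $x\in M$ and $r\le1$, where $c>0$ depends only on $n$, $D$ and $(K_p)$.
\end{lemma}

\begin{proof}
We first repeat a computation from \cite{PW}, in order to see that its constant does not depend on $p$. Along a minimizing ray from $x$ let $J(r)$ be the volume density in polar coordinates, and put $\xi=(J'/J-(n-1)/r)_+$. Where $\xi>0$, the Riccati inequality reads
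\[
 \xi'+\frac{\xi^2}{n-1}+\frac{2\xi}r\le\ric_- .
\]
For an integer $p\ge n$ we have $\frac1{n-1}-\frac1{2p-1}\ge\frac1{2n}$ and $2(2p-1)\ge n-1$. Hence
\[
 \frac{(\xi^{2p-1}J)'}{2p-1}\le\Big(\ric_-\,\xi^{2p-2}-\frac{\xi^{2p}}{2n}\Big)J .
\]
Integrating up to the cut locus and using H\"older's inequality gives $\|\xi\|_{2p}^2\le2nK_p$.

Let $V(r)=\mm(B(x,r))$. Integrating $(rJ)'\le nJ+r\xi J$ gives $rV'\le nV+r\int_{B(x,r)}\xi\,\d\mm$ for almost every $r$. Therefore
\[
 \frac{V'}V\le\frac nr+\sqrt{2nK_p}\;V^{-1/(2p)} .
\]
For $j\ge0$ let $R_j\le D$ be the smallest radius with $V(R_j)=e^{-j}$. Then
\[
 1\le n\log\frac{R_j}{R_{j+1}}+(R_j-R_{j+1})\sqrt{2nK_p}\;e^{(j+1)/(2p)} .
\]
Call $j$ \emph{bad} if $R_{j+1}>e^{-1/(2n)}R_j$. For bad $j$ the last term is at least $1/2$. Choosing $p=j$ and $p=4n$, respectively, we find $c_1=c_1(n,K_{4n})>0$ such that
\begin{equation}\label{eq:bad}
 \sum_{j\ge n\text{ bad}}K_j^{-1/2}\le\frac D{c_1},\qquad\text{and}\qquad R_j\ge c_1e^{-j/(8n)}\quad\text{for bad }j .
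\end{equation}

Call $j$ \emph{balanced} if at most half of the indices $0,\dots,j-1$ are bad. In that case $R_j\le De^{-j/(4n)}$. Fix $j_1\ge2n+2$ such that $De^{-j/(4n)}<c_1e^{-j/(8n)}$ for $j\ge j_1$. By \eqref{eq:bad}, a balanced $j\ge j_1$ is not bad, and so $j+1$ is balanced too.

Suppose that no index in $[j_1,j_2]$ is balanced. Then, whenever $j_1\le2l\le j_2$, the $l$-th bad index lies in $[n,2l]$. By \eqref{eq:bad} and the monotonicity of $(K_p)$,
\[
 \sum_{j_1\le2l\le j_2}K_{2l}^{-1/2}\le D/c_1 .
\]
This is false for some $j_2$ depending only on $n$, $D$ and $(K_p)$. Hence every $j\ge j_2$ is balanced, and $V(De^{-j/(4n)})\ge e^{-j}$ for these $j$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}(i)]
Lemma \ref{lma:volume} bounds the number of disjoint balls of any given radius, so precompactness follows from Gromov's criterion. It remains to verify \eqref{eq:kato} with a function satisfying \eqref{eq:osgood}. Constants below depend only on $n$, $(K_p)$ and the diameter bound.

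Let $T$ be the largest number in $(0,1]$ with $\kato_T(M)\le1/(3n)$. By \eqref{eq:diagonal} and Lemma \ref{lma:volume}, $p_s\le C_0s^{-2n}$ for $s\le T$. If $T<1$, then the continuity of $t\mapsto\kato_t(M)$ and \eqref{eq:lptokato} with $p=4n$ give $1/(3n)=\kato_T(M)\le C\sqrt T$. So in all cases $T\ge T_0$ for a uniform $T_0>0$.

For $t\le T_0$ we use \eqref{eq:lptokato} with $p(t)=4n+\lceil\log(1/t)\rceil$ and get $\kato_t(M)\le CtK_{p(t)}$. The semigroup property shows that $\kato_t$ is subadditive in $t$, so after enlarging $C$ this bound holds for all $t\le1$. The function $K(t)=CK_{p(t)}$ is non-increasing, and it satisfies \eqref{eq:osgood} because $\sum_pK_p^{-1/2}=\infty$. Now apply Theorem \ref{thm:kato}(i).
\end{proof}

\section{Proof of Theorems \ref{thm:kato}(ii) and \ref{thm:moments}(ii)}

As in \cite{CMT3}, the branching will come from geodesics which merge with a closed geodesic of a rotationally symmetric surface. Here the negative curvature is distributed over dyadic strips on both sides of the closed geodesic, in amounts adapted to the sequence $(K_p)$.

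\begin{proof}[Proof of Theorem \ref{thm:moments}(ii)]
We first construct the metrics. Then we show that all geodesics between two open sets touch the fixed set of a reflection, and finally we use the reflection to produce a branching plan. Constants may depend on the sequence $(K_p)$, but not on $p$.

\medskip
\textbf{Step 1: The metrics.}\\
Define $q_j>0$ by $q_j^{-1/2}=j^{-2}\sum_{i=1}^jiK_i^{-1/2}$. Changing the order of summation gives
\begin{equation}\label{eq:qsum}
 \sum_jq_j^{-1/2}\le2\sum_iK_i^{-1/2}<\infty .
\end{equation}
Keeping only the terms with $i\le\min\{j,p\}$ in the definition gives
\[
 q_j\le4K_p\max\{1,j/p\}^4\le CK_p2^{j/(2p)}\qquad\text{for all }j,p\in\N .
\]
Fix a non-zero $\beta\in C_c^\infty((1,2))$ with $0\le\beta\le1$, and put $q(y)=\sum_{j\ge1}q_j\beta(2^j|y|)$. Then
\begin{equation}\label{eq:qnorm}
 \int_\R q^p\,\d y\le2\sum_j2^{-j}q_j^p\le(CK_p)^p .
\end{equation}
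Let $F$ be the even convex $C^1$ function with $F(0)=0$ and $F''=q$. It is smooth away from $0$, and $F'>0$ on $(0,\infty)$. The $j$-th term of $q$ alone gives $F(y)\ge cq_j4^{-j}$ for $y\ge2^{1-j}$. So by \eqref{eq:qsum},
\begin{equation}\label{eq:finite}
 \int_0^1\frac{\d y}{\sqrt{F(y)}}<\infty .
\end{equation}

Define the smooth function $F_J$ in the same way from the first $J$ terms of $q$. Let $\zeta\in C_c^\infty((-2,2))$ be even, with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. For $\eta>0$ put $f_J=1+\eta\zeta F_J$ and $f=1+\eta\zeta F$. On the torus $\R^n/4\mathbb Z^n$, with coordinates $(x,y,w)$ where $y\in[-2,2]$ and $w$ has $n-2$ components, consider
\[
 g_J=f_J(y)^2\d x^2+\d y^2+|\d w|^2,\qquad g=f(y)^2\d x^2+\d y^2+|\d w|^2 .
\]
Then $g_J\to g$ in $C^1$. For small $\eta$ we have $1\le f_J\le f\le2$, and the metric $g_J$ satisfies $\ric_-\le|f_J''|/f_J\le\eta(q+C)$. By \eqref{eq:qnorm} and $K_p\ge K_1$, we can fix $\eta$ so small that all $g_J$ satisfy \eqref{eq:moments}.

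\medskip
\textbf{Step 2: Geodesics of $g$ touch $\{y=0\}$.}\\
For $0<\theta\le1/8$ let
\[
 P=\{0<x<\theta,\ 0<y<\theta\},\qquad Q=\{1/2<x<1/2+\theta,\ 0<y<\theta\}.
\]
We claim that, for small $\theta$, every geodesic from $P$ to $Q$ meets $\{y=0\}$. Suppose that one, parametrized on $[0,1]$, does not. Its projection $(x_t,y_t)$ to the two-dimensional factor is a geodesic of length at most $1/2+3\theta$. It therefore stays in $\{0<y<1\}$, where the metric is smooth.

The quantity $\omega=f^2\dot x$ is constant. Since $x$ changes by at least $1/4$ and $f\ge1$, we have $|\omega|\ge1/4$. The geodesic equation gives
\[
 \ddot y=\omega^2\frac{f'(y)}{f(y)^3}\ge\frac\eta{128}F'(y)>0 .
\]
Thus $y$ is strictly convex and $y<\theta$. Let $y_*$ be its minimum. On each of the at most two intervals where $y$ is monotone, multiplying by $\dot y$ and integrating from the minimum point gives
\[
 \dot y^2\ge\frac\eta{64}\big(F(y)-F(y_*)\big)\ge\frac\eta{64}F(y-y_*).
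\]
The last inequality holds because $F$ is convex and $F(0)=0$. Adding the lengths of the two intervals, we get
\[
 1\le\frac{16}{\sqrt\eta}\int_0^\theta\frac{\d y}{\sqrt{F(y)}} .
\]
By \eqref{eq:finite} this is false for small $\theta$, which proves the claim.

\medskip
\textbf{Step 3: A branching optimal plan.}\\
Let $\mu_0$ and $\nu$ be the normalized restrictions of the volume of $g$ to $P$ and $Q$, and take $\pi\in\gopt(\mu_0,\nu)$. The reflection $I(x,y,w)=(x,-y,w)$ is an isometry. For a geodesic $\gamma$ from $P$ to $Q$, let $\tilde\gamma$ be equal to $\gamma$ until it first meets $\{y=0\}$, and to $I\circ\gamma$ afterwards. Let $\bar\pi$ be the average of $\pi$ and its image under the Borel map $\gamma\mapsto\tilde\gamma$.

The plan $\bar\pi$ joins $\mu_0$ to the absolutely continuous measure $\mu_1=\frac12(\nu+I_\#\nu)$. It is concentrated on curves of constant speed, and their mean squared length is $W_2^2(\mu_0,\nu)$. The map $(x,y,w)\mapsto(x,|y|,w)$ is $1$-Lipschitz, fixes $\mu_0$ and sends $\mu_1$ to $\nu$. Hence $W_2(\mu_0,\nu)\le W_2(\mu_0,\mu_1)$, and so $\bar\pi\in\gopt(\mu_0,\mu_1)$.

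Any set of full $\bar\pi$-measure contains both $\gamma$ and $\tilde\gamma$ for $\pi$-almost every $\gamma$. These two curves agree on an initial interval and have different endpoints. So $\bar\pi$ is neither concentrated on a non-branching set nor induced by a map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kato}(ii)]
Whatever the sequence $(K_p)$ is, the metrics $g_J$ above lie between the flat metric and four times the flat metric. They therefore satisfy a uniform Nash inequality, and $p_s\le C_0s^{-n/2}$ for $s\le1$ with $C_0=C_0(n)\ge1$, see \cite[Chapter 4]{SC}. We carry out the construction with
\[
 K_p=\frac{K(\min\{1,e^{n+1-p}\})}{2C_0e^{n/2}} .
\]
This sequence is non-decreasing, and $\sum_pK_p^{-1/2}<\infty$ because \eqref{eq:osgood} fails. Given $t\in(0,1]$, let $p=n+\lceil\log(1/t)\rceil$. Then $t^{-1/p}\le e$ and $e^{n+1-p}\ge t$. By \eqref{eq:lptokato}, the Kato constants of $g_J$ satisfy $\kato_t\le2C_0e^{n/2}tK_p\le tK(t)$, as required.
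\end{proof}

\end{document}
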